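\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{The Enhanced Dissipation Rate of an Arbitrary Shear Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

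\begin{abstract}
We determine the dissipation time of a passive scalar in any bounded measurable steady shear flow, in every dimension and every $L^p$, up to constants depending only on the dimension. It is the longest mean time for which a diffusing particle keeps pace with a uniformly moving observer, and it can be read off from the profile by a formula involving capacity. We also obtain matching upper and lower bounds for spatially regular shear flows with arbitrary dependence on time.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

Let $\T=\R/2\pi\Z$ and $d\geq1$. A passive scalar on $\T\times\T^d$ which is carried by a shear flow and diffuses across its streamlines obeys
\begin{equation}\label{eq:pde}
\begin{cases}
\partial_t f+u(y)\partial_x f=\frac12\nu\Delta_y f,\\
f(0)=f_0,
\end{cases}
\end{equation}
with profile $u:\T^d\to\R$ and diffusivity $\nu>0$. We write $S_\nu(t)$ for the solution operator, $P_k$ for the projection onto the mode $e^{ikx}$, and $\|\cdot\|_{p\to p}$ for the operator norm on $L^p$.

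If $d=1$ and $u$ is smooth, with critical points of order at most $n_0$, then for $\nu/|k|$ small
\begin{equation}\label{eq:classical}
\|S_\nu(t)P_k\|_{2\to2}\leq C\exp\Big(-c|k|^{\frac{2}{n_0+3}}\nu^{\frac{n_0+1}{n_0+3}}t\Big).
\end{equation}
This \emph{enhanced dissipation} estimate was proved with a logarithmic loss in \cite{BCZ17}, and without it in \cite{Wei21,ABN22,CZG23}. Its sharpness was shown in \cite{CZD21}. Our starting point is the paper of Villringer \cite{Vil24}, who derives \eqref{eq:classical} by the Malliavin calculus.

The estimate has been extended in several ways. For $d=1$ and continuous $u$, Wei \cite{Wei21} gave a general lower bound on the $L^2$ decay rate, which underlies the results on rough profiles in \cite{CCZW21,GG23,RR25}. Gardner, Liss and Mattingly \cite{GLM24} proved decay in every $L^p$ for a class of piecewise smooth profiles with finitely many critical points, again for $d=1$. For $d\geq2$, Coti Zelati and Gallay \cite{CZG23} treated Morse functions. The leading eigenvalues are described in \cite{AB25} for non-degenerate critical points with $d=1$, and in \cite{ABM26} for isolated critical points modelled on homogeneous polynomials. Each of these works gives either a one-sided bound or a sharp result for a particular class of profiles.

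Here we find the rate for every profile. With $B$ a standard Brownian motion in $\R^d$ and $k\in\R\setminus\{0\}$, set
\begin{equation}\label{eq:tau}
\tau_k=\sup_{y\in\T^d,\ \lambda\in\R}\E\inf\left\{t\geq0:\left|\int_0^tu(y+\sqrt\nu B_s)\dd s-\lambda t\right|\geq\frac1{|k|}\right\}.
\end{equation}
Thus $\tau_k$ is the longest mean time for which a particle stays within distance $1/|k|$ of an observer moving downstream at constant speed.

\begin{theorem}\label{thm:main}
There are constants $C,c>0$, depending only on $d$, with the following property. For every non-constant $u\in L^\infty(\T^d)$, every $\nu>0$, $k\in\Z\setminus\{0\}$ and $p\in[1,\infty]$, we have $0<\tau_k<\infty$ and
\begin{equation}\label{eq:main}
\begin{aligned}
\|S_\nu(t)P_k\|_{p\to p}&\leq Ce^{-ct/\tau_k}&&\text{for all }t\geq0,\\
\|S_\nu(t)P_k\|_{p\to p}&\geq\tfrac12&&\text{for all }t\leq c\tau_k.
\end{aligned}
\end{equation}
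Both bounds remain true with $P_k$ replaced by $1-P_0$ and $\tau_k$ by $\tau_1$.
\end{theorem}

The rate $1/\tau_k$ is therefore optimal for each $u$, in the sense that any bound $Me^{-\mu t}$ valid for all $t$ has $\mu\leq C\log(2M)/\tau_k$. We make no claim about the best value of $c$, or about the spectrum.

The time $\tau_k$ also has a deterministic description. Extend $u$ periodically to $\R^d$, and let $\B_r(y)$ be the open ball of radius $r$ about $y$, with $\B_r=\B_r(0)$. For a compact subset $K$ of a ball $\B$, let $\capa(K,\B)$ be the infimum of $\int|\nabla\zeta|^2$ over $\zeta\in C_c^\infty(\B)$ with $0\leq\zeta\leq1$ and $\zeta=1$ near $K$. We call $\B_r(y)$ \emph{$\gamma$-flat} if there are $\lambda\in\R$ and a compact $K\subset\overline{\B_r(y)}$ such that $\capa(K,\B_{2r}(y))\leq\gamma^2r^{d-2}$ and
\begin{equation}\label{eq:flat}
\left|\int(u-\lambda)\varphi\right|\leq\gamma\frac{\nu}{|k|}r^{\frac d2-1}\|\nabla\varphi\|_{L^2}
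\qquad\text{for all real }\varphi\in C_c^\infty(\B_r(y)\setminus K).
\end{equation}

\begin{theorem}\label{thm:capacity}
There is $\gamma_0(d)\in(0,1)$ such that the following holds for $0<\gamma\leq\gamma_0$. Let $u,\nu,k$ be as in Theorem \ref{thm:main}, and let $\ell_k$ be the supremum of the radii of $\gamma$-flat balls. Then
\[
c\,\ell_k^2/\nu\leq\tau_k\leq C\,\ell_k^2/\nu,
\]
where $C,c>0$ depend only on $d$ and $\gamma$.
\end{theorem}

Sets of small capacity are discarded in the same way in the criteria of Molchanov and of Maz'ya and Shubin \cite{MS05} for Schr\"odinger operators with nonnegative potentials. Our potential $ik(u-\lambda)$ is imaginary and changes sign, and the $H^{-1}$ norm in \eqref{eq:flat} accounts for the resulting cancellation.

\begin{remark}
For $d=1$ any nonempty $K$ has capacity at least $1/r$, so $K=\emptyset$. If $U'=u$, this gives
\[
\ell_k=\sup\left\{r:r\,\omega_1(r)\leq\frac{\gamma^2\nu^2}{k^2}\right\},\qquad
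\omega_1(r)=\inf_{y,b,\lambda}\int_{y-r}^{y+r}|U(z)-b-\lambda z|^2\dd z.
\]
The function $\omega_1$ is the one introduced in \cite{Wei21}, and for $d=1$, $p=2$ and continuous $u$, decay at rate $\nu/\ell_k^2$ is Wei's result. Our theorems show that his bound is sharp for every profile. In particular, his sufficient condition for the rate $\nu^{\alpha/(\alpha+2)}$ as $\nu\to0$, namely $\omega_1(r)\geq cr^{2\alpha+3}$ for small $r$, is also necessary.
\end{remark}

\begin{remark}
Two natural simplifications are false. First, the exit time in \eqref{eq:tau} cannot be replaced by the time at which the variance of the displacement reaches $k^{-2}$. If $u$ is smooth and non-constant, that variance is at least $c_\epsilon\nu^{-2}$ at time $\epsilon/\nu$, for all $y$ and any $\epsilon>0$. Yet $\tau_k\geq c/\nu$ if $u$ is constant on some ball.

Second, $K$ cannot be omitted when $d\geq2$. Let $u$ be the indicator of a ball of radius $\rho$. Points have zero capacity, so $\ell_k\to\infty$ as $\rho\to0$, uniformly in $\nu$ and $k$. On the other hand, take for $\varphi$ a sum of periodic translates of one mean-zero test function with $\int u\varphi>0$. This shows that if $\nu/|k|$ is small in terms of $\rho$, then \eqref{eq:flat} with $K=\emptyset$ fails for all $r\geq C(d)$.
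\end{remark}

Coti Zelati and Gallay \cite{CZG23} expected the rate in higher dimensions to be governed by the degeneracy of the critical points, and their result to extend to Morse--Bott functions. The next statement confirms this, with no assumption on the shape of the critical set.

\begin{corollary}\label{cor:type}
Let $u\in C^{n_0+1}(\T^d)$, and suppose that $\nabla u,\dots,\nabla^{n_0+1}u$ have no common zero. There are $C,\tilde\nu>0$, independent of $\nu$ and $k$, such that
\[
\tau_k\leq C|k|^{-\frac2{n_0+3}}\nu^{-\frac{n_0+1}{n_0+3}}\qquad\text{whenever }\nu/|k|\leq\tilde\nu.
\]
If $n_0$ is the smallest such integer, a matching lower bound holds. Moreover, \eqref{eq:classical} holds for small $\nu/|k|$ when $\T^d$ is replaced by a smooth bounded domain $\Omega$ with Neumann conditions, provided $u\in C^{n_0+1}(\overline\Omega)$ satisfies the same hypothesis on $\overline\Omega$.
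\end{corollary}

We turn to time-dependent profiles. Earlier results concern special forms of time dependence, such as slowly moving critical points \cite{CH23}, a modulated amplitude \cite{BN25}, or rigid translation \cite{BCN26}. We allow any $u\in L^1_{\rm loc}(\R;C^{m+1}(\T^d))$, where $m\geq2$. For a time interval $I$, let $S_I^k$ be the propagator of the $k$-th mode over $I$. Define $\Phi_I$ by $\partial_s\Phi_I=u$ and $\int_I\Phi_I(s,\cdot)\dd s=0$, and put
\begin{equation}\label{eq:W}
\W_I=k^2\inf_{y\in\T^d}\sum_{j=1}^m\frac{(\nu|I|)^j}{|I|}\int_I|\nabla^j\Phi_I(s,y)|^2\dd s.
\end{equation}
We compare the two times
\begin{align*}
t_{\rm dis}&=\inf\{t>0:\|S^k_I\|_{p\to p}\leq\tfrac12\text{ whenever }|I|=t\},\\
t_*&=\inf\{t>0:\W_I\geq1\text{ whenever }|I|=t\}.
\end{align*}
Note that $\|S_I^k\|_{p\to p}\leq2^{1-|I|/t_{\rm dis}}$ for every $I$.

\begin{theorem}\label{thm:unsteady}
Let $\nu>0$, $k\neq0$ and $p\in[1,\infty]$. Assume one of the following.
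\begin{enumerate}[label=\textup{(\roman*)}]
\item $|\nabla^{m+1}u|\leq M$ everywhere, and $t_0=(|k|M)^{-\frac2{m+3}}\nu^{-\frac{m+1}{m+3}}$.
\item All the profiles $u(s,\cdot)$ lie in a finite-dimensional space $E\subset C^{m+1}(\T^d)$ such that $\nabla v,\dots,\nabla^mv$ have no common zero for any non-constant $v\in E$, and $t_0=1/\nu$.
\end{enumerate}
Then
\[
c\min\{t_*,t_0\}\leq\min\{t_{\rm dis},t_0\}\leq C\min\{t_*,t_0\},
\]
where $C,c>0$ depend only on $d$, $m$ and, in case \textup{(ii)}, on $E$.
\end{theorem}

If $u$ is bounded in $C^\infty(\T^d)$, then (i) with $m$ large identifies every dissipation time of size $O(\nu^{-\beta})$, $\beta<1$. Case (ii) covers trigonometric polynomials of a given degree with arbitrary locally integrable coefficients. Here is an example, in which $\asymp$ denotes comparability up to absolute constants.

\begin{corollary}\label{cor:translate}
Let $d=1$ and $u(t,y)=\sin(y-at)$. There is an absolute constant $c>0$ such that, for $\nu\leq c|k|$, $|a|\leq c|k|$ and all $p\in[1,\infty]$,
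\[
\frac1{t_{\rm dis}}\asymp
\begin{cases}
(\nu|k|)^{1/2},&|a|\leq\nu^{3/4}|k|^{1/4},\\
(\nu k^2a^2)^{1/5},&\nu^{3/4}|k|^{1/4}\leq|a|\leq(\nu k^2)^{1/3},\\
\nu k^2/a^2,&|a|\geq(\nu k^2)^{1/3}.
\end{cases}
\]
\end{corollary}

The first regime is that of \cite{CH23}. In the second, the rate $\nu^{2/5}$ at $a\sim\nu^{1/2}$ was predicted in \cite{VBS07}. For $a\sim\nu^\ell$ with $\frac13<\ell<\frac34$, Benthaus, Coclite and Nobili \cite{BCN26} proved decay at rate $\nu^{(1+2\ell)/5}$, with a prefactor that diverges as $\nu\to0$. They asked whether the prefactor can be removed, and whether their scaling in $k$ is the true one. Corollary \ref{cor:translate} answers both questions, proves sharpness, and gives the rate for $0<\ell\leq\frac13$.

\begin{remark}
For general time-dependent profiles, no quantity that is monotone in $|k|$, as $\tau_k$ and $t_*$ are, can be comparable to $t_{\rm dis}$ uniformly in $u$. Some restriction in Theorem \ref{thm:unsteady} is thus unavoidable. Take $d=\nu=1$, $p=2$ and $u_n=\eta_n(t)\phi_n(y)$. Here $\eta_n\geq0$ is smooth, $1$-periodic, supported in $[0,1/n]+\Z$ and of mean one, while $\phi_n:\T\to[0,\pi]$ is smooth and equals $\pi\one_{[0,\pi]}$ at distance more than $1/n$ from the jumps. The propagator over $[0,1/n]$ and its adjoint converge strongly to multiplication by $\mu^k$, where $\mu=1-2\one_{[0,\pi]}$. By compactness of the heat semigroup, the propagator over $[0,1]$ converges in norm to $e^{\Delta/2}\mu^k$. For $k=2$ this is the heat operator, so $t_{\rm dis}\to\infty$. For $k=1$ we have $\|e^{\Delta/2}\mu e^{\Delta/2}\|_{2\to2}<1$, so $t_{\rm dis}$ stays bounded.
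\end{remark}

\subsection{Stochastic and Analytic Preliminaries}\label{sec:prelim}
Let $u$ be steady, and write $L=\frac\nu2\Delta$, $Y_s=y+\sqrt\nu B_s$ and $A_t=\int_0^tu(Y_s)\dd s$. A subscript on $\E$ or $\PP$ indicates the starting point. Then $S_\nu(t)f(x,y)=\E_yf(x-A_t,Y_t)$, and the $k$-th mode evolves by
\begin{equation}\label{eq:FK}
S^k_tg(y)=\E_y\big[e^{-ikA_t}g(Y_t)\big]=e^{t(L-iku)}g(y).
\end{equation}
For integer $k$ we have $\|S_\nu(t)P_k\|_{p\to p}=\|S_t^k\|_{p\to p}$, but we shall use $S^k_t$ for all real $k$. It satisfies $|S_t^kg|\leq e^{tL}|g|$, and $S^k_tg$ is continuous for $t>0$. By time reversal $S_t^k$ is its own transpose, so duality and interpolation give
\begin{equation}\label{eq:order}
\|S_t^k\|_{2\to2}\leq\|S_t^k\|_{p\to p}\leq\|S_t^k\|_{\infty\to\infty}\leq1.
\end{equation}

To pass from $L^2$ to $L^\infty$ we localise, as in \cite{Sim80}. For $0<T\leq t$, let $N\subset\T^d$ be the ball of radius $4\sqrt{d\nu t}$ about $y$. Then
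\begin{equation}\label{eq:local}
\PP_y(Y_t\notin N)\leq\frac1{16},\qquad|S_T^kg(y)|\leq C(d)\Big(\frac tT\Big)^{d/4}\frac{\|g\|_{L^2}}{|N|^{1/2}}.
\end{equation}
The first bound is Chebyshev's inequality. The second holds because the heat kernel at time $T$ has $L^2$ norm at most $C\max\{1,(\nu T)^{-d/4}\}$, while $|N|\leq C\min\{1,(\nu t)^{d/2}\}$.

We use Wei's form of the Gearhart--Pr\"uss theorem \cite[Theorem 1.3]{Wei21}: an m-accretive operator $H$ on a Hilbert space satisfies
\begin{equation}\label{eq:GP}
\|e^{-tH}\|\leq e^{\frac\pi2-t\Psi},\qquad\Psi=\inf\{\|(H-i\mu)g\|:\mu\in\R,\ g\in D(H),\ \|g\|=1\}.
\end{equation}

We also need the maximal inequality that comes from the Lyons--Zheng decomposition \cite{LZ88}. For $\nu=1$ and $\chi\in C_c^\infty(\R^d)$,
\begin{equation}\label{eq:LZ}
\int_{\R^d}\E_y\sup_{s\leq t}\left(|\chi(Y_s)-\chi(y)|^2+\Big|\int_0^s\Delta\chi(Y_r)\dd r\Big|^2\right)\dd y\leq Ct\|\nabla\chi\|_{L^2}^2.
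\end{equation}
Indeed, let $M_s=\chi(Y_s)-\chi(Y_0)-\frac12\int_0^s\Delta\chi(Y_r)\dd r$, and let $\widehat M$ be the same functional of the path reversed on $[0,t]$. The two quantities in \eqref{eq:LZ} are multiples of $M_s\mp(\widehat M_t-\widehat M_{t-s})$. Doob's inequality applies to $M$, and also to $\widehat M$ because $\int\PP_y\dd y$ is invariant under reversal.

Finally, we recall two facts from the Malliavin calculus \cite{Nua06}. Let $Y_0$ be independent of $B$, and let $\G=\sigma(Y_0,B_1)$. The Wiener integrals of the elements of
\[
\mathfrak H=\Big\{h\in L^2([0,1];\R^d):\int_0^1h=0\Big\}
\]
form an isonormal process which is independent of $\G$ and generates the Brownian bridge. Let $\D$ be the corresponding Malliavin derivative. The chaos expansion gives, for real $F\in\mathbb D^{1,2}$,
\begin{equation}\label{eq:chaos}
\big\|\E[\D F|\G]\big\|_{\mathfrak H}^2\leq\Var(F|\G)\leq\E\big[\|\D F\|_{\mathfrak H}^2\big|\G\big].
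\end{equation}
The left side is the contribution of the first chaos, and the upper bound is the Gaussian Poincar\'e inequality.

\subsection{Main ideas of the proof}
For a single mode we prove a cycle of four implications. Slow decay in $L^2$ produces a quasimode $g$. On a suitable ball $g$ is close to a constant outside a set of small capacity, and dividing its equation by $g$, as Wei does for $d=1$, shows that the ball is flat. In a flat ball, \eqref{eq:LZ} keeps a particle close to a uniformly moving observer. Such a particle prevents cancellation in \eqref{eq:FK}, so decay in $L^\infty$ is slow. By \eqref{eq:local}, decay in $L^2$ is then slow as well.

The modes cannot simply be summed in $L^\infty$, since $\|S_t^k\|_{2\to2}$ need not tend to zero as $k\to\infty$. We instead split off a fixed fraction of the transition kernel whose modes are $O(k^{-2})$, and argue as in Doeblin's theorem. Shifting the Brownian path, as in \cite{Vil24}, would cost a derivative of $u$. We therefore cut the path in two, slow one piece down and speed the other up, and integrate by parts in the cutting time. This is loosely analogous to the perturbation of jump times on Poisson space in \cite{CP90}. Analyticity of the heat semigroup bounds the cost independently of $u$.

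For time-dependent flows we return to the Malliavin derivative used in \cite{Vil24}. The argument there rests on inverse moments of $\|\D F\|_{\mathfrak H}$, where $F$ is the phase in \eqref{eq:FK}. However, we only need $|\E[e^{iF}|\G]|$ to be bounded away from $1$ on average. Applying \eqref{eq:chaos} to $F-\sin F$ reduces this to a lower bound on a variance and an upper bound on a \emph{positive} moment of $\|\D F\|_{\mathfrak H}$. Neither requires regularity in time.

\section{Proof of the Main Results for Steady Flows}

We first deduce the results from two lemmas, which are proved in Section \ref{sec:steadybounds}. Constants depend only on $d$ unless we say otherwise. For real $k\neq0$, set
\[
T_p(k)=\inf\{t>0:\|S_t^k\|_{p\to p}\leq\tfrac12\}.
\]
By \eqref{eq:order}, $T_2\leq T_p\leq T_\infty$. Also $T_2<\infty$ for non-constant $u$. Otherwise the compact operator $S_1^k$ would preserve the norm of some nonzero function. By the energy identity the corresponding solution would be constant in $y$, which forces $u$ to be constant.

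By scaling, $\B_r(y)$ is $\gamma$-flat exactly when, for some $\lambda$ and some compact $K\subset\overline{\B_1}$, the function
\begin{equation}\label{eq:V}
V(z)=\frac{kr^2}{\nu}\big(u(y+rz)-\lambda\big)
\end{equation}
satisfies
\begin{equation}\label{eq:flat1}
\capa(K,\B_2)\leq\gamma^2,\qquad\Big|\int V\varphi\Big|\leq\gamma\|\nabla\varphi\|_{L^2}\quad\text{for all real }\varphi\in C_c^\infty(\B_1\setminus K).
\end{equation}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:capacity}}

\begin{lemma}\label{lem:cycle}
There is $\gamma_0(d)\in(0,1)$ such that the following hold for $0<\gamma\leq\gamma_0$ and real $k\neq0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $0<t<T_2(k)$ and $0<\epsilon\leq\epsilon_0(d,\gamma)$, there is a $\gamma$-flat ball of radius $\epsilon\sqrt{\nu t}$.
\item If there is a $\gamma$-flat ball of radius $r$, then $\tau_k\geq r^2/(32d\nu)$.
\item $\tau_k\leq50\,T_\infty(k)$.
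\item $T_\infty(k)\leq CT_2(k)$.
\end{enumerate}
\end{lemma}

The second lemma is the integration by parts in time. Fix a probability density $\eta\in C_c^\infty((\frac13,\frac23))$. For $T>0$, define
\[
D_\theta=\frac{A_{\theta T}}{\theta}-\frac{A_T-A_{\theta T}}{1-\theta},\qquad\Theta=\int\eta(\theta)\frac{1-\cos D_\theta}{2}\dd\theta\in[0,1].
\]
Here $D_\theta/T$ is the difference between the mean velocities before and after time $\theta T$.

\begin{lemma}\label{lem:ibp}
For every $u\in L^\infty$, $\nu,T>0$ and $k\neq0$, the operator $Q^kg(y)=\E_y[\Theta e^{-ikA_T}g(Y_T)]$ satisfies $\|Q^k\|_{2\to2}\leq Ck^{-2}$, with an absolute constant $C$.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:capacity}]
Lemma \ref{lem:cycle} gives
\[
\epsilon_0^2T_2\leq\ell_k^2/\nu\leq32d\,\tau_k\leq1600d\,T_\infty\leq CT_2.
\]
This proves Theorem \ref{thm:capacity}. Taking $\gamma=\gamma_0$, it also shows that $c\tau_k\leq T_p(k)\leq C\tau_k$ for all $p$ and all real $k\neq0$. In particular $\tau_k<\infty$, and clearly $\tau_k\geq1/(|k|\|u\|_{L^\infty})$. Since $\|S_t^k\|_{p\to p}$ is at most $2^{1-t/T_p}$, and exceeds $\frac12$ for $t<T_p$, we obtain \eqref{eq:main}.

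The lower bound for $1-P_0$ follows from the case $k=1$. For the upper bound, note that $\tau_k$ is non-increasing in $|k|$. We may therefore choose $T=C\tau_1$ so that
\begin{equation}\label{eq:allk}
\|S^k_s\|_{p\to p}\leq\tfrac12\qquad\text{for all }s\geq T/3,\ p\in[1,\infty]\text{ and real }|k|\geq1.
\end{equation}
Put $Qf(x,y)=\E_y[\Theta f(x-A_T,Y_T)]$, which acts as $Q^k$ on the $k$-th mode. Both $Q$ and $S_\nu(T)-Q$ preserve positivity. By the Markov property and \eqref{eq:allk}, for $\theta\in(\frac13,\frac23)$,
\[
|\E_ye^{-iD_\theta}|=\big|S^{1/\theta}_{\theta T}S^{-1/(1-\theta)}_{(1-\theta)T}1(y)\big|\leq\tfrac12.
\]
Hence $\E_y\Theta\geq\frac14$ for all $y$, and $\|S_\nu(T)-Q\|_{\infty\to\infty}\leq\frac34$.

Let $|f|\leq1$ and $P_0f=0$, and let $f_k(y)$ be the Fourier coefficients of $f$. For $t=(n+2)T$, write
\[
S_\nu(t)f=S_\nu(T)\big(S_\nu(T)-Q\big)S_\nu(nT)f+S_\nu(T)QS_\nu(nT)f.
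\]
The first term is bounded by $\frac34$. In the second, fix $y$, take $N$ as in \eqref{eq:local}, and split $f=f\one_{N^c}+f\one_N$. The piece $f\one_{N^c}$ contributes at most $\PP_y(Y_t\notin N)\leq\frac1{16}$. By \eqref{eq:local}, Lemma \ref{lem:ibp} and \eqref{eq:allk}, the piece $f\one_N$ contributes, for almost every $x$, at most
\[
\sum_{k\neq0}\big|S_T^kQ^kS^k_{nT}(f_k\one_N)(y)\big|\leq C(n+2)^{d/4}2^{-n}\sum_{k\neq0}k^{-2}.
\]
This is at most $\frac1{16}$ for a suitable $n=n(d)$. Thus $\|S_\nu(t)f\|_{L^\infty}\leq\frac78$, and iteration gives the bound for $p=\infty$. The transpose of $S_\nu(t)$ is the semigroup for $-u$, which has the same $\tau_1$. This gives the case $p=1$, and interpolation gives the rest.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:type}]
In this proof constants may depend on $u$ and $n_0$. Suppose that $\B_r(y)$ is $\gamma$-flat with $r\leq1$, and take $V$ and $K$ as in \eqref{eq:flat1}. Let $\Pi$ be the Taylor polynomial of $V$ at $0$ of degree $n_0+1$, and let $M=\|\Pi\|_{L^\infty(\B_1)}$. The hypothesis and the uniform continuity of $\nabla^{n_0+1}u$ give
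\[
M\geq c|k|r^{n_0+3}/\nu,\qquad\|V-\Pi\|_{L^\infty(\B_1)}\leq o(1)M\quad\text{as }r\to0,
\]
uniformly in $y,\lambda,\nu,k$. Take $\zeta$ admissible for $\capa(K,\B_2)$ with $\|\nabla\zeta\|_{L^2}\leq2\gamma$, so that $\int\zeta\leq C\gamma$. Fix a cutoff $\chi\in C_c^\infty(\B_1;[0,1])$ equal to $1$ on $\B_{1/2}$, and set $\varphi=\chi(1-\zeta)\Pi/M$. By equivalence of norms on polynomials, $\|\nabla\varphi\|_{L^2}\leq C$ and
\[
\int V\varphi\geq\frac1M\int\chi\Pi^2-M\int\zeta-o(1)M\geq\big(c-C\gamma-o(1)\big)M.
\]
Fix $\gamma$ and $r_0$ small. For $r\leq r_0$, \eqref{eq:flat1} now yields $M\leq C$, so $r\leq r_1:=C(\nu/|k|)^{1/(n_0+3)}$. If $\nu/|k|$ is small then $r_1<r_0$, and no flat ball has its radius in $(r_1,r_0]$. Lemma \ref{lem:cycle}(a) forces $\epsilon_0^2\nu T_2\leq r_1^2$, which is the upper bound.

If $n_0$ is minimal, then $\nabla u,\dots,\nabla^{n_0}u$ vanish at some $y$. The ball of radius $c(\nu/|k|)^{1/(n_0+3)}$ about $y$ is flat with $K=\emptyset$ and $\lambda=u(y)$, and Lemma \ref{lem:cycle}(b) gives the lower bound. For the Neumann problem, the bound on $T_2$ follows in the same way, using Remark \ref{rem:neumann} below in place of Lemma \ref{lem:cycle}(a).
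\end{proof}

\subsection{Proof of the bounds on the modes}\label{sec:steadybounds}

\begin{proof}[Proof of Lemma \ref{lem:cycle}]
(a) Apply \eqref{eq:GP} to $H=-L+iku$. As $\|S_t^k\|_{2\to2}>\frac12$, we have $t\Psi<\frac\pi2+\log2<3$. So there are $\lambda\in\R$ and $g\in H^2(\T^d)$ with
\[
-Lg+ik(u-\lambda)g=h,\qquad\|h\|_{L^2}<\frac3t\|g\|_{L^2}.
\]
Applying $S^k_s$ with $s$ small to both $g$ and $h$, we may assume that they are bounded. Then $\Delta g\in L^\infty$, so $g\in C^1$. Pairing the equation with $g$ gives $\frac\nu2\|\nabla g\|_{L^2}^2<\frac3t\|g\|_{L^2}^2$. With $r=\epsilon\sqrt{\nu t}$ and $\epsilon\leq1$, it follows that
\begin{equation}\label{eq:quasi}
\int\Big(r^2|\nabla g|^2+\frac{r^4}{\nu^2}|h|^2\Big)<15\epsilon^2\int|g|^2,
\end{equation}
the integrals being over $\T^d$. Extend $g$ and $h$ periodically. Averaging over centres, we find $y$ such that \eqref{eq:quasi} holds with both integrals over $\B_{2r}(y)\subset\R^d$.

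Rescale this ball to $\B_2$, and absorb the factor $r^2/\nu$ into $h$. With $V$ as in \eqref{eq:V},
\begin{equation}\label{eq:g}
-\tfrac12\Delta g+iVg=h,\qquad\int_{\B_2}\big(|\nabla g|^2+|h|^2\big)<15\epsilon^2\int_{\B_2}|g|^2.
\end{equation}
For small $\epsilon$, the Poincar\'e inequality bounds $\|g\|_{L^2(\B_2)}$ by a constant times the modulus of the mean of $g$ on $\B_2$. Normalising this mean to be $1$, we get
\begin{equation}\label{eq:gsmall}
\|g-1\|_{H^1(\B_2)}+\|h\|_{L^2(\B_2)}\leq C\epsilon.
\end{equation}
Let $K=\{z\in\overline{\B_1}:|g(z)-1|\geq\frac12\}$, and let $\chi\in C_c^\infty(\B_2;[0,1])$ equal $1$ on $\B_1$. The Lipschitz function $\min\{1,4\chi|g-1|\}$ equals $1$ near $K$. Mollifying it shows that $\capa(K,\B_2)\leq C\epsilon^2$.

Now let $\varphi\in C_c^\infty(\B_1\setminus K)$ be real, so that $\frac12<|g|<\frac32$ on its support. Testing \eqref{eq:g} with $\varphi/g$ gives
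\[
i\int V\varphi=\int\frac{h\varphi}{g}-\frac12\int\frac{\nabla g\cdot\nabla\varphi}{g}+\frac12\int\varphi\,\frac{\nabla g\cdot\nabla g}{g^2}.
\]
To control the last term, test \eqref{eq:g} with $|\varphi|\bar g$ and take real parts. The potential drops out, leaving
\[
\int|\varphi||\nabla g|^2\leq3\int|h||\varphi|+\frac32\int|\nabla g||\nabla\varphi|.
\]
Together with \eqref{eq:gsmall} and the Poincar\'e inequality for $\varphi$, these give $|\int V\varphi|\leq C\epsilon\|\nabla\varphi\|_{L^2}$. So \eqref{eq:flat1} holds once $\epsilon\leq c\gamma$.

\smallskip
(b) By Brownian scaling, it suffices to show that \eqref{eq:flat1} implies the following: for Brownian motion $Y$ with $\nu=1$ and some starting point, the mean exit time of $\int_0^sV(Y_\sigma)\dd\sigma$ from $(-1,1)$ is at least $1/(32d)$.

Let $Y_0$ be uniform on $\B_{1/2}$. Its law is dominated by a multiple of Lebesgue measure, so \eqref{eq:LZ} applies. Put $t_1=1/(16d)$ and $\mathcal O=\B_1\setminus K$, and let $\mathcal E$ be the event that $Y_s\in\mathcal O$ for all $s\leq t_1$. By Doob's inequality, $Y$ leaves $\B_1$ by time $t_1$ with probability at most $4dt_1=\frac14$. Take $\zeta$ admissible for $\capa(K,\B_2)$ with $\|\nabla\zeta\|_{L^2}\leq2\gamma$. By \eqref{eq:LZ}, the probability of meeting $K$ by time $t_1$ is at most
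\[
\E\sup_{s\leq t_1}\zeta(Y_s)^2\leq C\|\zeta\|_{H^1}^2\leq C\gamma^2.
\]
Hence $\PP(\mathcal E)\geq\frac34-C\gamma^2$.

By \eqref{eq:flat1} and the Riesz representation theorem, there is $w\in H_0^1(\mathcal O)$ with $\Delta w=V$ in $\mathcal O$ and $\|\nabla w\|_{L^2}\leq\gamma$. Extend $w$ by zero, and let $w_n$ and $V_n$ be the mollifications of $w$ and $V$ at scale $1/n$. Then $\Delta w_n=V_n$ at distance more than $1/n$ from $\mathcal O^c$. On $\mathcal E$, this identity holds along the whole path for large $n$. Each $Y_s$ has a density, so $\int_0^{t_1}|V_n-V|(Y_s)\dd s\to0$ in $L^1$, and almost surely along a subsequence. Fatou's lemma and \eqref{eq:LZ} for $w_n$ give
\[
\E\left[\one_{\mathcal E}\sup_{s\leq t_1}\Big|\int_0^sV(Y_\sigma)\dd\sigma\Big|^2\right]\leq C\gamma^2.
\]
If $\gamma_0$ is small, the exit time thus exceeds $t_1$ with probability at least $\frac12$. Its mean is at least $t_1/2$ for some starting point.

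\smallskip
(c) Let $t>T_\infty$, $y\in\T^d$ and $b\in\R$, and put $q=\PP_y(|kA_t-b|\leq1)$. Then
\[
\tfrac12\geq|S_t^k1(y)|\geq\E_y\cos(kA_t-b)\geq q\cos1-(1-q),
\]
so $q\leq0.98$. This holds for all $y$ and $b$. By the Markov property, for any $y$ and $\lambda$ the exit time in \eqref{eq:tau} exceeds $nt$ with probability at most $0.98^n$. Summing over $n\geq0$ gives $\tau_k\leq50t$.

\smallskip
(d) Let $T>T_2$, $t=(n+1)T$ and $|g|\leq1$. Split $g=g\one_{N^c}+g\one_N$ and write $S_t^k=S_T^kS^k_{nT}$. By \eqref{eq:local},
\[
|S_t^kg(y)|\leq\tfrac1{16}+C(n+1)^{d/4}2^{-n},
\]
which is at most $\frac12$ for a suitable $n=n(d)$.
\end{proof}

\begin{remark}\label{rem:neumann}
Part (a) also holds for the Neumann problem in a smooth bounded domain $\Omega$, with the flat ball contained in $\Omega$, provided $\epsilon$ and $r=\epsilon\sqrt{\nu t}$ are small in terms of $\Omega$ and $\gamma$. Only the choice of the ball changes. By the trace inequality on hypersurfaces parallel to $\partial\Omega$,
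\[
\int_{\operatorname{dist}(\cdot,\partial\Omega)<4r}|g|^2\leq Cr\big(\|g\|_{L^2}^2+\|g\|_{L^2}\|\nabla g\|_{L^2}\big)\leq C(r+\epsilon)\|g\|_{L^2}^2\leq\tfrac12\|g\|_{L^2}^2.
\]
Averaging over centres at distance more than $2r$ from $\partial\Omega$ then gives \eqref{eq:quasi} on some $\B_{2r}(y)\subset\Omega$, with $30$ in place of $15$.
\end{remark}

\begin{proof}[Proof of Lemma \ref{lem:ibp}]
For $\operatorname{Re}z>0$ and $\xi\in\R$, let $G(z,\xi)=e^{zL-i\xi u}$ on $L^2(\T^d)$. By Trotter's formula it is the strong limit of $(e^{zL/n}e^{-i\xi u/n})^n$. These operators are contractions depending holomorphically on $z$, so the same is true of $G$. By Duhamel's formula, $G$ is also norm continuous in $\xi$. Define
\[
Z(\theta,\sigma)=\eta(\theta)\,G(\theta T,k\sigma T)\,G\big((1-\theta)T,k(1-\sigma)T\big),
\]
extended by zero to all $\theta\in\R$. For real $\sigma$, the product of the two operators is a holomorphic family of contractions in the strip $0<\operatorname{Re}\theta<1$. Cauchy's estimates give
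\begin{equation}\label{eq:Z}
\sup_{\theta,\sigma\in\R}\|\partial_\theta^2Z(\theta,\sigma)\|_{2\to2}\leq C,
\end{equation}
with $C$ depending only on $\eta$.

For $j\in\{-1,0,1\}$, the Markov property and \eqref{eq:FK} yield
\[
\eta(\theta)\,\E_y\big[e^{-ijD_\theta-ikA_T}g(Y_T)\big]
=\eta(\theta)\,S_{\theta T}^{k+j/\theta}S_{(1-\theta)T}^{k-j/(1-\theta)}g(y)
=Z\big(\theta,\theta+\tfrac jk\big)g(y).
\]
Expand $\frac12(1-\cos D_\theta)=\frac14(2-e^{iD_\theta}-e^{-iD_\theta})$, and substitute $\sigma=\theta+j/k$ in each of the three resulting integrals. We obtain
\[
Q^k=\frac14\int_\R\Big(2Z(\sigma,\sigma)-Z\big(\sigma-\tfrac1k,\sigma\big)-Z\big(\sigma+\tfrac1k,\sigma\big)\Big)\dd\sigma.
\]
The integrand is a second difference in the first variable, so its norm is at most $Ck^{-2}$ by \eqref{eq:Z}. It vanishes outside three intervals of length $\frac13$, and the lemma follows.
\end{proof}

\section{Proof of the Main Result for Time-Dependent Flows}

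Constants now depend on $d$ and $m$. The theorem follows from bounds on a single time interval, which are proved in Section \ref{sec:unsteadybounds}. Alongside $\W_I$ we use the remainder
\[
\Rem_I=k^2\frac{(\nu|I|)^{m+1}}{|I|}\int_I\|\nabla^{m+1}\Phi_I(s,\cdot)\|_{L^\infty}^2\dd s,
\]
and we write $3I$ for the interval whose middle third is $I$.

\subsection{Proof of Theorem \ref{thm:unsteady}}

\begin{lemma}\label{lem:interval}
There is $c_0>0$ such that, for all $p\in[1,\infty]$ and every interval $I$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item if $\Rem_I\leq c_0\W_I$, then $\|S^k_{3I}\|_{p\to p}\leq1-c_0\min\{1,\W_I\}$;
\item if $\W_I+\Rem_I\leq c_0$, then $\|S^k_I\|_{p\to p}>\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:unsteady}]
In case (i), $|\nabla^{m+1}\Phi_I|\leq M|I|$, so $\Rem_I\leq(|I|/t_0)^{m+3}$. In case (ii), compactness gives $\|\nabla^{m+1}v\|_{L^\infty}^2\leq C(E)\sum_{j=1}^m|\nabla^jv(y)|^2$ for all $v\in E$ and $y\in\T^d$. As $\Phi_I(s,\cdot)\in E$, we get $\Rem_I\leq C(E)\nu|I|\W_I$ when $\nu|I|\leq1$. In both cases,
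\begin{equation}\label{eq:RW}
\Rem_I\leq C\frac{|I|}{t_0}(1+\W_I)\qquad\text{for }|I|\leq t_0.
\end{equation}
Next, $\int_I|\nabla^j\Phi_I(s,y)|^2\dd s$ is the least value of $\int_I|\nabla^j\Phi(s,y)|^2\dd s$ over all time primitives $\Phi$ of $u$. Its weight in \eqref{eq:W} is non-decreasing in $|I|$. Therefore
\begin{equation}\label{eq:super}
\W_I\geq\sum_i\W_{I_i}\qquad\text{for non-overlapping intervals }I_i\subset I.
\end{equation}

Suppose that $t_*<t<\epsilon t_0$, with $\epsilon$ a small constant. Every $I$ of length $t$ has $\W_I\geq1$, and hence $\Rem_I\leq c_0\W_I$ by \eqref{eq:RW}. Iterating Lemma \ref{lem:interval}(a) gives $t_{\rm dis}\leq Ct$. This proves the upper bound when $t_*<\epsilon t_0$, and otherwise it is trivial.

Now let $t<\min\{t_*,t_0\}$. Some interval of length $t$ has $\W<1$. By \eqref{eq:super} it contains an interval $I$ of length $t/n$ with $\W_I<1/n$, and then $\Rem_I\leq C/n$ by \eqref{eq:RW}. For a large constant $n$, Lemma \ref{lem:interval}(b) gives $\|S_I^k\|_{p\to p}>\frac12$. The propagators are contractions, so the same holds for subintervals of $I$. Thus $t_{\rm dis}\geq t/n$.
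\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:translate}]
Case (ii) applies with $m=2$ and $E=\operatorname{span}\{\sin,\cos\}$. After a translation in $y$ we may take $I=[-t/2,t/2]$. A time primitive of $u$ is $a^{-1}(\cos y\cos as+\sin y\sin as)$. Let $\alpha$ and $\beta$ be the variances of $a^{-1}\cos as$ and $a^{-1}\sin as$ for $s$ uniform on $I$, understood as limits if $a=0$. Then
\[
\alpha\asymp\min\{a^2t^4,a^{-2}\},\qquad\beta\asymp\min\{t^2,a^{-2}\}.
\]
The two functions are uncorrelated by parity, so $\W_I=k^2\nu t\min\{\alpha+\nu t\beta,\beta+\nu t\alpha\}$. For $\nu t\leq1$ this gives
\[
\W_I\asymp
\begin{cases}
k^2(\nu a^2t^5+\nu^2t^4),&|a|t\leq1,\\
k^2\nu t/a^2,&|a|t\geq1.
\end{cases}
\]
Let $t$ be the reciprocal of the claimed rate. In each regime $\nu t\leq\max\{(\nu/|k|)^{1/2},a^2/k^2\}$ and $\W_I\asymp1$, so $t_*\asymp t$ by \eqref{eq:super}. If $c$ is small, then $t_*$ is a small fraction of $t_0=1/\nu$, and Theorem \ref{thm:unsteady} gives $t_{\rm dis}\asymp t_*$.
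\end{proof}

\subsection{Proof of the bounds on a single interval}\label{sec:unsteadybounds}

We use the notation of \eqref{eq:chaos}, and the seminorm $\sigma(F)=(\E\Var(F|\G))^{1/2}$. The following inequality takes the place of inverse moment estimates.

\begin{lemma}\label{lem:phase}
Let $F\in\mathbb D^{1,2}$ be real, with $\E\|\D F\|^4_{\mathfrak H}<\infty$, and let $\delta=1-\E\big|\E[e^{iF}|\G]\big|$. Then
\[
\sigma(F)\leq(2\delta)^{1/2}+\big(8\delta\,\E\|\D F\|_{\mathfrak H}^4\big)^{1/4}.
\]
\end{lemma}

\begin{proof}
Subtracting a bounded $\G$-measurable variable from $F$ changes none of these quantities. We may thus assume that $\E[e^{iF}|\G]\geq0$, so that $\E(1-\cos F)=\delta$. Then $\sigma(\sin F)^2\leq\E\sin^2F\leq2\delta$. By \eqref{eq:chaos}, Cauchy--Schwarz and the bound $(1-\cos F)^4\leq8(1-\cos F)$,
\[
\sigma(F-\sin F)^2\leq\E\big[(1-\cos F)^2\|\D F\|_{\mathfrak H}^2\big]\leq\big(8\delta\,\E\|\D F\|_{\mathfrak H}^4\big)^{1/2}.
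\]
The triangle inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:interval}]
Write $I=[s_1-t,s_1]$, and set $\psi(s,z)=-k\Phi_I(s_1-ts,\sqrt{\nu t}\,z)$ for $s\in[0,1]$ and $z\in\R^d$. Then $\int_0^1\psi(s,\cdot)\dd s=0$. In the variable $z$, with $Y_s=Y_0+B_s$, the Feynman--Kac formula reads
\[
S_I^kg(z)=\E_z\big[e^{-iF_\psi}g(Y_1)\big],\qquad\text{where}\quad F_\phi=\int_0^1\partial_s\phi(s,Y_s)\dd s.
\]
Moreover $\W_I=\min_yw(y)^2$ and $\Rem_I=\rho^2$, where
\[
w(y)^2=\sum_{j=1}^m\int_0^1|\nabla^j\psi(s,y)|^2\dd s,\qquad\rho^2=\int_0^1\|\nabla^{m+1}\psi(s,\cdot)\|_{L^\infty}^2\dd s.
\]
Fix $y$, translate it to the origin, and write $w=w(0)$. Let $\Pi(s,\cdot)$ be the Taylor polynomial of $\psi(s,\cdot)$ at $0$ of degree $m$. Since $m+1\geq3$, both $\phi=\Pi$ and $\phi=\psi-\Pi$ satisfy
\begin{equation}\label{eq:envelope}
|\nabla^j\phi(s,z)|\leq n_\phi(s)(1+|z|)^m,\qquad j=1,2,3,
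\end{equation}
with $\|n_\Pi\|_{L^2(0,1)}\leq Cw$ and $\|n_{\psi-\Pi}\|_{L^2(0,1)}\leq C\rho$.

\smallskip
(a) The transpose of $S^k_{3I}$ is the propagator of the time-reversed flow, which has the same $\W_I$ and $\Rem_I$. By duality and interpolation it suffices to take $p=\infty$. The propagator over the first third of $3I$ is a contraction, and that over the last third is dominated by the heat semigroup. So for $|g|\leq1$,
\[
|S^k_{3I}g(0)|\leq\E\big|\E[e^{iF_\psi}|\G]\big|=:1-\delta,
\]
where $Y_0$ is now a standard Gaussian vector. Since $y$ was arbitrary, it is enough to show that $\delta\geq c\min\{1,w^2\}$ when $\rho^2\leq c_0w^2$.

We first bound the Malliavin derivative from above. As a function of $r\in[0,1]$, $\D_rF_\phi$ is obtained from $-\int_0^r\nabla\partial_s\phi(s,Y_s)\dd s$ by subtracting its mean. It\^o's formula gives
\[
\int_0^r\nabla\partial_s\phi(s,Y_s)\dd s+\nabla\phi(0,Y_0)
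=\nabla\phi(r,Y_r)-\int_0^r\nabla^2\phi(s,Y_s)\dd B_s-\frac12\int_0^r\nabla\Delta\phi(s,Y_s)\dd s.
\]
Therefore $\|\D F_\phi\|_{\mathfrak H}$ is at most the $L^2(\dd r)$ norm of the right side. By \eqref{eq:envelope}, the Burkholder--Davis--Gundy inequality and the moments of $\sup_s|Y_s|$, we get $\E\|\D F_\phi\|_{\mathfrak H}^4\leq C\|n_\phi\|_{L^2}^4$. In particular, using \eqref{eq:chaos},
\begin{equation}\label{eq:upper}
\E\|\D F_\psi\|_{\mathfrak H}^4\leq C(w+\rho)^4,\qquad\sigma(F_{\psi-\Pi})\leq C\rho.
\end{equation}

Next we bound $\sigma(F_\Pi)$ from below. Let $\mathcal P$ be the finite-dimensional space of $\R^d$-valued polynomials of degree less than $m$, with the $L^2$ norm of the standard Gaussian measure. The curve $\xi(s)=\nabla\Pi(s,\cdot)\in\mathcal P$ is absolutely continuous, has mean zero, and satisfies $\|\xi\|_{L^2(0,1;\mathcal P)}\geq cw$. Given $Y_0=z$ and $B_1=b$, the vector $Y_s$ is Gaussian with mean $z+sb$ and covariance $s(1-s)\mathrm{Id}$. So the conditional expectation of $v(Y_s)$, for $v\in\mathcal P$, is $(\Lambda_b(s)v)(z)$, where
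\[
\Lambda_b(s)=\exp\big(sb\cdot\nabla+\tfrac12s(1-s)\Delta\big):\mathcal P\to\mathcal P.
\]
Let $q_b:[0,1]\to\mathcal P$ be the primitive of $\Lambda_b\xi'$ with mean zero. Then
\[
\E[\D_rF_\Pi\,|\,Y_0=z,\ B_1=b]=-q_b(r)(z).
\]
Integrating $\xi'=\Lambda_b^{-1}q_b'$ by parts, we see that $\xi(r)$ differs by a constant element of $\mathcal P$ from
\[
\Lambda_b(r)^{-1}q_b(r)-\int_0^r(\Lambda_b^{-1})'(s)\,q_b(s)\dd s.
\]
For $|b|\leq1$, the operators $\Lambda_b^{-1}$ and $(\Lambda_b^{-1})'$ are uniformly bounded on $\mathcal P$. As $\xi$ has mean zero, it follows that $\|\xi\|_{L^2(0,1;\mathcal P)}\leq C\|q_b\|_{L^2(0,1;\mathcal P)}$. The lower bound in \eqref{eq:chaos} and the independence of $Y_0$ and $B_1$ now give
\begin{equation}\label{eq:lower}
\sigma(F_\Pi)^2\geq\PP(|B_1|\leq1)\inf_{|b|\leq1}\|q_b\|^2_{L^2(0,1;\mathcal P)}\geq cw^2.
\end{equation}

If $c_0$ is small, \eqref{eq:upper} and \eqref{eq:lower} yield $\sigma(F_\psi)\geq cw$. By Lemma \ref{lem:phase},
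\[
cw\leq(2\delta)^{1/2}+C\delta^{1/4}w.
\]
One of the two terms on the right is at least $cw/2$, so $\delta\geq c\min\{1,w^2\}$.

\smallskip
(b) Take $y$ to be a minimiser of $w$. Let $\mathcal C_R$ be the image of the cube $[-R,R]^d$ in the rescaled torus. For $R\geq1$, set $g=e^{i\psi(1,\cdot)}\one_{\mathcal C_{R^2+R}}$. By It\^o's formula,
\[
F_\psi=\psi(1,Y_1)-\psi(0,Y_0)-J,\qquad J=\int_0^1\nabla\psi(s,Y_s)\cdot\dd B_s+\frac12\int_0^1\Delta\psi(s,Y_s)\dd s.
\]
For $z\in[-R^2,R^2]^d$, \eqref{eq:envelope} gives $\E_z|J|\leq CR^{2m}(w+\rho)$. Hence
\[
|S^k_Ig(z)|=\big|\E_z\big[e^{iJ}\one_{\mathcal C_{R^2+R}}(Y_1)\big]\big|\geq1-\PP(|B_1|>R)-CR^{2m}(w+\rho).
\]
Since $|\mathcal C_{R^2}|\geq(1+1/R)^{-d}|\mathcal C_{R^2+R}|$, we conclude that for every $p$
\[
\|S_I^k\|_{p\to p}\geq(1+1/R)^{-d}\big(1-dR^{-2}-CR^{2m}(w+\rho)\big).
\]
This exceeds $\frac12$ if we choose first $R$ large and then $c_0$ small.
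\end{proof}

\end{document}
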